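# The classification of ancient conformally flat Yamabe flows with nonnegative Ricci curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify all complete, locally conformally flat ancient Yamabe flows with nonnegative Ricci curvature in every dimension $n\ge3$. We assume no curvature bound, noncollapsing, symmetry or self-similarity. On the universal cover, every such flow is rotationally symmetric. Apart from Euclidean space and the round sphere, the flows are parametrized by two real numbers and a finite measure on an explicit interval. They include a compact positively curved flow of Type II and an infinite-dimensional family of positively curved eternal flows that are not solitons.

## 1. Introduction

### 1.1 Previous results

Yamabe solitons are studied as possible singularity models. Daskalopoulos and Sesum [DS] proved that locally conformally flat (LCF) gradient solitons with positive sectional curvature are rotationally symmetric. Cao, Sun and Zhang [CSZ] showed that all nontrivial complete gradient solitons are warped products, which in particular settles the LCF case with $\mathrm{Ric}\ge0$. See also [CMM, Ma].

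A blow-up limit, however, is a priori only an ancient solution. In dimension two, compact ancient solutions were classified by Daskalopoulos, Hamilton and Sesum [DHS]. For $n\ge3$, the known results are constructions and conditional rigidity theorems.

- King [K] found explicit ancient flows on $\mathbb S^n$. Daskalopoulos, del Pino, King and Sesum [DPKS] constructed a five-parameter family of Type I flows by merging two shrinking solitons.
- Daskalopoulos, del Pino and Sesum [DPS] constructed Type II bubble towers. Chen, Kim and Musso [CKM] constructed ancient flows on $\mathbb S^n$ without rotational symmetry. In both constructions the Ricci curvature changes sign.
- An eternal LCF flow with bounded curvature and positive Ricci curvature is a steady soliton if its scalar curvature attains its space-time maximum [DS]. See also [CDK].

We give a complete classification under the hypotheses LCF and $\mathrm{Ric}\ge0$. To our knowledge, even rotational symmetry was not known in this class. By [CKM], it fails without the Ricci hypothesis.

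### 1.2 Results

Put $k=n-2$. We normalize time so that the flow is
$$\partial_tg=-\frac{R}{(n-1)(n-2)}\,g.\tag{1}$$
With $g_c=ds^2+g_{\mathbb S^{n-1}}$, the shrinking cylinder is then $|t|g_c$, $t<0$.

**Definition.** A *neck flow* is an ancient solution $g=W(s,t)g_c$ of (1) on $\mathbb R\times\mathbb S^{n-1}$ with $\mathrm{Ric}\ge0$ and $W/|t|\to1$ locally uniformly in $s$ as $t\to-\infty$. We identify neck flows that agree for $t\ll0$.

For $t\ll0$, each end of a neck flow is either complete or closes up smoothly at a point (Corollary 2.5). So a neck flow defines a complete ancient flow on $\mathbb R\times\mathbb S^{n-1}$, $\mathbb R^n$ or $\mathbb S^n$. In the first case it is a shrinking cylinder. In the other two its forward continuation is unique, by (Q5) below.

**Theorem A.** *Let $g(t)$ be an ancient Yamabe flow of complete LCF metrics with $\mathrm{Ric}\ge0$ on a simply connected manifold of dimension $n\ge3$. Then $g(t)$ is flat, a shrinking round sphere, or the completion of a neck flow. In particular it is rotationally symmetric.*

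To classify neck flows, set
$$m=\min\{k/2,\sqrt k\},\qquad c=\frac1m+\frac mk,\qquad M=\frac{kc}2,\qquad \gamma=\frac k4,\qquad\beta=1+\gamma .$$
Thus $m=k/2<M$ if $n\le5$, and $m=\sqrt k=M$ if $n\ge6$. Put $\theta=5/4$ in the first case and $\theta=1$ in the second. Let $\tau=-\log|t|$. The *potential* of a neck flow is
$$z(s,\tau)=\frac k{4\beta}\int_{\mathbb R}e^{-k|s-s'|/2}\Big(1-\big(W(s',t)/|t|\big)^\beta\Big)\,ds' .$$
Let $E_\xi=e^{\xi s+(1+\xi^2/k)\tau}$. For $a,b\in\mathbb R$ and a finite measure $\nu\ge0$ on $[-m,m]$, define
$$h_{a,b,\nu}=e^\tau(a+bs)+\int\Big[\frac{E_\xi-e^\tau(1+\xi s)}{\xi^2}+\frac{E_\xi-E_{2M-\xi}}{M-\xi}+\frac{E_\xi-E_{-2M-\xi}}{M+\xi}\Big]d\nu(\xi).\tag2$$
The integrand is extended continuously across the zeros of the denominators.

**Theorem B.** *For every neck flow there is a unique triple $(a,b,\nu)$ such that*
$$z=h_{a,b,\nu}+O\big(e^{5\tau/4}+e^{\theta m(|s|-c|\tau|)}\big)\qquad\text{for }|s|\le c|\tau|,\ \tau\ll0.\tag3$$
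*Every triple arises from exactly one neck flow.*

The coordinate $s$ is determined by the flow up to $s\mapsto\pm s+s_0$. The geometry can be read off from the triple.

**Theorem C.**

1. *Replacing $t$ by $t+t_0$ replaces $a$ by $a+t_0$ and fixes $b,\nu$. Replacing $(s,\tau)$ by $(s+s_0,\tau+\tau_0)$, that is, translating and rescaling, multiplies $\nu$ by $E_\xi(s_0,\tau_0)$.*
2. *The triples $(a,0,0)$ give cylinders. All others give positive sectional curvature.*
3. *The end $s=+\infty$ is complete if and only if $\nu([0,m])=0$ and $b+\int|\xi|^{-1}d\nu\le0$. The other end is described symmetrically.*
4. *The triple $(0,0,\delta_0)$ gives a flow on $\mathbb S^n$ of Type II: $\limsup_{t\to-\infty}|t|\max R=\infty$.*
5. *If $\nu\neq0$ has compact support in $(-m,0)$ and $b+\int|\xi|^{-1}d\nu<0$, the flow is a complete eternal flow on $\mathbb R^n$ and is not a soliton.*

By (1) and uniqueness, $\nu=0$, $b\ne0$ gives steady solitons. Likewise a single atom at $\xi\ne0$ gives a shrinking soliton, when $a,b$ are chosen to cancel the affine terms in (2).

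### 1.3 Quoted results and method

We use standard parabolic theory and the following results.

- **(Q1)** A complete simply connected LCF manifold with $\mathrm{Ric}\ge0$ is conformal to $\mathbb S^n$, $\mathbb R^n$ or $\mathbb R\times\mathbb S^{n-1}$ [Z, CH].
- **(Q2)** A conformal metric on $\mathbb R^n$ with constant positive scalar curvature is round [CGS].
- **(Q3)** Round metrics minimize the Yamabe quotient in their conformal class. This is the sharp Sobolev inequality.
- **(Q4)** The Yamabe flow on a compact LCF manifold preserves $\mathrm{Ric}>0$ [Ch].
- **(Q5)** For $p>1$, smooth positive solutions of $\partial_tu^p=\Delta u$ on $\mathbb R^n$ are determined by their initial data, without growth conditions [HP].

Theorem A combines a compactness theorem with the reflection method, which Ye [Y] used for the Yamabe flow. Theorem B rests on the fact that $z$ solves a concave fully nonlinear equation of Fisher–KPP type.

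The analogy with KPP was pointed out in [DPKS], and the threshold speeds for solitons appear in [DKS]. Parametrizing entire solutions of the semilinear KPP equation by measures is due to Hamel and Nadirashvili [HN], whose conjecture for that equation was recently proved in [GWZ]. Those results do not apply to our singular equation, in which $z$ can change sign, and we do not use them.

## 2. Compactness

Let $p=\frac{n+2}{n-2}$, and write conformal metrics as $e^{2\phi}g_{\mathbb S^n}=u^{4/k}g_{\mathbb S^n}$. Then (1) becomes
$$k\,u^{p-1}u_t=-Lu,\qquad L=-\Delta+\tfrac{n(n-2)}4 .\tag4$$
The same equation holds in any conformal background, with its conformal Laplacian.

Call a conformal metric or flow on $\mathbb S^n$ *admissible* if it is smooth with $\mathrm{Ric}\ge0$ outside a finite, time-independent set $Z$. By (Q1), the flows in Theorem A are admissible. Admissible flows satisfy $u_t\le0$. Let $\Gamma$ be the sum of the Green functions of $L$ with poles in $Z$, and put $\ell=\inf e^{2\phi}$.

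**Lemma 2.1.** *With constants depending only on $n$, we have $\ell\asymp(\int u)^{4/k}$ and $\|\phi-\frac12\log\ell\|_{H^1}\le C$. Along an admissible flow, $\ell$ is Lipschitz and $-C\le\ell'\le0$.*

*Proof.* The positive supersolution $u$ extends across $Z$, so $Lu$ is a positive measure of mass $\frac{n(n-2)}4\int u$. The Green function is bounded below, which gives the first claim. Testing $Lu\ge0$ with $\eta^2/u$, where $\eta$ cuts off $Z$, gives $\int|\nabla\log u|^2\le C$, and the second claim follows.

At a spatial minimum of $v=u+\varepsilon\Gamma$ we have $Lu=Lv\le Cv$, hence $v_t\ge-Cv/\ell$. Letting $\varepsilon\to0$ gives $\log\ell(t')-\log\ell(t)\le C\int_{t'}^t\ell^{-1}$ for $t'<t$. This implies the last claim. ∎

By a *limit metric* we mean a weak $H^1$ limit of admissible $\phi_j$. The Green representation bounds $u_j$ in $L^r$ for some $r>1$. Hence $u_j\to u$ in $L^1$, and $Lu\ge0$.

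Given $P\ne P'$, identify $\mathbb S^n\setminus\{P,P'\}$ conformally with the cylinder, with $P$ at $s=-\infty$. Write $g=e^{2\varphi}g_c$. If $\nabla'$ and $\Delta'$ denote operators on $\mathbb S^{n-1}$, then
$$\mathrm{Ric}(\partial_s,\partial_s)=-(n-1)\varphi_{ss}-\Delta'\varphi-k|\nabla'\varphi|^2.$$
Averaging over $\mathbb S^{n-1}$ gives
$$-(n-1)\,\bar\varphi_{ss}\ \ge\ k\,\overline{|\nabla'\varphi|^2}.\tag5$$
This holds in distributions across $Z$, since points have zero capacity. It holds for limit metrics by lower semicontinuity. So $\bar\varphi$ is concave. We call $P$ a *pole* of the metric if $\bar\varphi$ is nonincreasing.

**Lemma 2.2.** *Being a pole is independent of $P'$. It is preserved under weak limits and under increasing the metric. A limit metric has at most two poles, and if it has two it is a round cylinder.*

*Proof.* In stereographic coordinates with $P'=\infty$, write $g=e^{2f}|dx|^2=u^{4/k}|dx|^2$. Let $f(x,r)$ be the mean of $f$ over $\partial B_r(x)$. Then $\bar\varphi(\log r)=f(P,r)+\log r$. So $P$ is a pole if and only if $\lim_{r\to0}f(P,r)/\log(1/r)\ge1$.

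Jensen's inequality and the Riesz representation of the positive superharmonic function $u$ give
$$\inf_{B_r(x)}u\le e^{kf(x,r)/2}\le\operatorname*{avg}_{\partial B_r(x)}u\le2^k\inf_{B_r(x)}u.\tag6$$
Hence the limit above does not depend on the chart, and it is monotone in $g$. Monotonicity of $\bar\varphi$ passes to weak limits. If $P$ and $P'$ are both poles, then $\bar\varphi$ is constant, and so $\varphi$ is constant by (5). ∎

**Lemma 2.3.** *Let $\phi_j$ be admissible flows on $[t_0,t_1]$ with $\phi_j(t_0)\rightharpoonup\phi$, and suppose $P$ is not a pole of $\phi$. Then $P$ has a neighborhood on which $\phi_j(t)\le C_\delta$ for all $t\ge t_0+\delta$ and all large $j$.*

*Proof.* Use stereographic coordinates with $P=0$. There are $r_1<r_2$ and $\lambda\in(0,1)$ with $f(0,r_1)-f(0,r_2)<\lambda\log(r_2/r_1)$. Spherical means converge locally uniformly in the center. So the same inequality holds for $f_j(t_0)$, for all centers near $0$ and all large $j$.

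Concavity in $\log r$ now gives $f_j(x,r)\le C+\lambda\log(1/r)$ for $r\le r_1$. By (6), the function $u=u_j(t_0)$ satisfies
$$\operatorname*{avg}_{B_r(x)}u\le Cr^{-\alpha}\quad\text{for small }|x|,r,\qquad\text{where }0<\alpha<\tfrac k2=\tfrac2{p-1}.\tag7$$

We claim that (7) implies $\operatorname{avg}_{B_r(x)}u^p\le Cr^{-p\alpha}$. We use Hedberg's argument [He]. Let $\omega$ be the restriction of $-\Delta u$ to $B_{2r}(x)$. By (7), $\omega(B_\rho)\le C\rho^{n-2-\alpha}$ for every ball $B_\rho$.

On $B_r(x)$, the function $u$ is at most $Cr^{-\alpha}$ plus the Newtonian potential of $\omega$. For every $\rho>0$ this potential is at most $C(\rho^2\omega^*+\rho^{-\alpha})$, where $\omega^*$ is the maximal function. So it is at most $C(\omega^*)^{\alpha/(2+\alpha)}$. Since $p\alpha/(2+\alpha)<1$, the weak $(1,1)$ inequality gives
$$\operatorname*{avg}_{B_r(x)}(\omega^*)^{\frac{p\alpha}{2+\alpha}}\le C\big(r^{-n}\omega(\mathbb R^n)\big)^{\frac{p\alpha}{2+\alpha}}\le Cr^{-p\alpha}.$$
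This proves the claim.

Let $U=\int_{t_0}^{t_0+\delta}u_j\,dt$. By (4), $0\le-\Delta U\le Cu^p$. There are no point masses, because $U\le\delta u$ satisfies (7) with $\alpha<n-2$. Hence
$$-\tfrac d{dr}\operatorname*{avg}_{\partial B_r(x)}U\le Cr^{1-p\alpha}.$$
Also $u_j(t)\le U/\delta$ for $t\ge t_0+\delta$. If $p\alpha<2$, this bounds $u_j(t)$. Otherwise it gives (7) at time $t_0+\delta$ with any exponent larger than $p\alpha-2$. Since $\alpha$ lies below the repelling fixed point of $\alpha\mapsto p\alpha-2$, finitely many repetitions finish the proof. ∎

Where $u$ is bounded above and below, (4) is uniformly parabolic and holds weakly across $Z$. So the flow is smooth there, with interior estimates.

**Proposition 2.4.** *Let $g_j$ be admissible flows on $(-\infty,0]$ with $\ell_j(0)\asymp1$. A subsequence converges to an admissible flow, weakly at each time and smoothly on compact subsets of $(\mathbb S^n\setminus\Sigma)\times(-\infty,0]$. Here $\Sigma$ has at most two points and is the set of poles of the limit for $t\ll0$.*

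*Proof.* By Lemma 2.1 we may assume weak convergence at all negative integer times. By Lemma 2.2 the pole sets increase as time decreases, and they stabilize to a set $\Sigma$ with at most two points. Now apply Lemma 2.3. ∎

**Corollary 2.5.** *Each end of a neck flow is either complete for all $t\ll0$ or closes up smoothly for all $t$.*

*Proof.* If the end is a pole at some time, then at all earlier times $W$ is nondecreasing toward that end, so the end is complete. Otherwise apply Lemma 2.3 to a constant sequence. ∎

We shall also use an inequality of Herrero and Pierre [HP]. Work in the background $g_c$. Let $\eta$ be a translate of a high power of a fixed cutoff supported in $|s|\le1$, so that $|L\eta|\le C\eta^{1/p}$. Then (4) and Hölder's inequality give
$$\Big|\frac d{dt}\Big(\int u^p\eta\Big)^{1-1/p}\Big|\le C.\tag8$$

## 3. Rotational symmetry

Let $g$ be an admissible ancient flow. A *backward limit* is a limit, as in Proposition 2.4, of $\ell(t_j)^{-1}g(t_j+\ell(t_j)t)$ with $t_j\to-\infty$.

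**Proposition 3.1.** *Either $g$ is a shrinking round sphere, or there are $t_j\to-\infty$ and $\lambda_j>0$ such that $\lambda_jg(t_j)$ converges smoothly on $\mathbb S^n\setminus\Sigma$ to a round cylinder ($|\Sigma|=2$) or to Euclidean space ($|\Sigma|=1$).*

*Proof.* **Step 1.** Suppose that a backward limit has no pole at some time $t_0<0$. By Lemma 2.3, $g$ is smooth on $\mathbb S^n$ and the convergence is smooth for $t>t_0$.

The Yamabe quotient of a compact flow decreases, strictly unless $R$ is spatially constant. It is therefore constant along the limit, which is round by (Q2). So the quotient of $g(t)$ never exceeds the round value. By (Q3) it is constant, and $g$ is round.

If some backward limit has two poles at some time, we are done by Lemma 2.2. So assume that every backward limit has exactly one pole at all negative times, and that none has a flat time slice. We derive a contradiction.

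**Step 2: $\ell(t)\asymp|t|$.** The upper bound follows from Lemma 2.1. Let $\tilde\ell=(\int u)^{4/k}\asymp\ell$. If $\tilde\ell(t_j-\ell(t_j))/\tilde\ell(t_j)\to1$ for some $t_j\to-\infty$, the corresponding limit is static on $[-1,0]$. It is then given by a positive harmonic function on $\mathbb R^n$, hence is flat, which we have excluded.

Therefore $\tilde\ell(t-\ell(t))\ge\tilde\ell(t)+\delta\ell(t)$ for some $\delta>0$ and all $t\ll0$. Iterating $t\mapsto t-\ell(t)$ gives the lower bound.

The limits of $\lambda_j^{-1}g(\lambda_jt)$, with $t<0$ and $\lambda_j\to\infty$, are thus rescaled backward limits on each interval $(-\infty,t']$. Fix a point $P$ that is the pole of one of them, and let $\mathcal K$ be the set of those with pole $P$. By Lemma 2.2 and Proposition 2.4, $\mathcal K$ is compact under smooth convergence away from $P$. It is also invariant under parabolic rescaling.

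Take $g_\infty\in\mathcal K$ and write $g_\infty(t)=|t|v^{4/k}g_0$. Here $g_0$ is a fixed conformal metric on $\mathbb S^n\setminus\{P\}$ that equals $g_c$ on the end $s\ge0$, with $P$ at $s=+\infty$. By compactness of $\mathcal K$, the function $\log v$ and its derivatives are bounded on compact sets, uniformly in $\tau\in\mathbb R$.

**Step 3: these bounds are uniform on the end.** The spherical mean $\overline{\log v}$ is concave and nondecreasing in $s$, so it is bounded below for $s\ge0$. Apply (8) to $u=|t|^{k/4}v$, which tends to zero locally as $t\to0$. This gives $\int v^p\eta\le C$ for all translates $\eta$. By Jensen's inequality, $\overline{\log v}$ is bounded above. Concavity now gives $0\le\partial_s\overline{\log v}\le C/s$.

Let $s_j\to\infty$ and let $\tau_j$ be arbitrary. Translate and rescale $g_\infty$ so that $(s_j,\tau_j)$ becomes $(0,0)$. By Lemma 2.1 and the trace inequality, the new flows have $\ell_j(-1)\asymp1$. Any limit has constant spherical mean at $t=-1$, so its poles are the two ends. By Proposition 2.4 the convergence is smooth on the cylinder. This proves the uniform bounds.

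**Step 4.** We use a weighted energy, as in [GS]. We have $v^{p-1}v_\tau=-\frac1kL_0v+\frac k4v^p$, where $L_0=-\Delta+V_0$ is the conformal Laplacian of $g_0$. Let $\omega_\varepsilon$ equal $e^{-\varepsilon s}$ on the end and $1$ elsewhere, and put
$$\mathcal E_\varepsilon=\int\Big(\frac{|\nabla v|^2+V_0v^2}{2k}-\frac{k\,v^{p+1}}{4(p+1)}\Big)\omega_\varepsilon .$$
By Step 3, $|\mathcal E_\varepsilon|\le C/\varepsilon$ and
$$\mathcal E_\varepsilon'=-\int v^{p-1}v_\tau^2\omega_\varepsilon+\frac\varepsilon k\int_{s>0}v_\tau v_s\omega_\varepsilon\le-C^{-1}\int v_\tau^2\omega_\varepsilon+C\varepsilon .$$
So $\int v_\tau^2\omega_\varepsilon\le C\varepsilon$ at some time. Letting $\varepsilon\to0$, we obtain an element of $\mathcal K$ with a time slice of constant positive scalar curvature. By (Q2) that slice has no pole, a contradiction. ∎

**Proposition 3.2.** *In the second alternative of Proposition 3.1, each $g(t)$ is invariant under inversion in every sphere containing $\Sigma$. Hence $g$ is flat if $|\Sigma|=1$, and $g=W(s,t)g_c$ if $|\Sigma|=2$.*

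*Proof.* Since $u_t\le0$, the flow is smooth off $\Sigma$ at all times, so we may take $Z=\Sigma=\{P,P'\}$. We allow $P=P'$.

Let $B$ be a closed round ball disjoint from $\Sigma$. Choose the round background metric so that $B$ is a hemisphere. Let $H$ be the opposite hemisphere and $\iota$ the reflection exchanging them.

The limit is $u_\infty=C(|x-P||x-P'|)^{-k/2}$, in chordal distance. Thus $u_\infty-u_\infty\circ\iota$ is positive inside $H$, has positive inward derivative on $\partial H$, and tends to infinity at $\Sigma$. It follows that $d=u-u\circ\iota\ge0$ on $H$ at time $t_j$, for large $j$. Away from $\Sigma$ this is due to $C^1$ convergence. Near $\Sigma$ it is due to the minimum principle for $Lu\ge0$.

On $H\setminus\Sigma$ we have $d_t=-k^{-1}u^{1-p}Ld+Vd$. The coefficient $V$ is bounded on compact time intervals, because $u$ is bounded below and $u\circ\iota$ is smooth on $\bar H$. For large $C$, the function $e^{-Ct}d+\varepsilon\Gamma$ therefore has no negative minimum. So $d\ge0$ for $t\ge t_j$, and hence for all $t$.

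Each side of a sphere containing $\Sigma$ is a limit of such balls $B$. The two resulting inequalities give the invariance. ∎

## 4. Estimates for symmetric flows

Let $g=W(s,t)g_c$ be admissible and ancient. Put
$$T=-\tau=\log|t|,\qquad w=\log(|t|/W),\qquad q=w_s/2,\qquad\kappa=q_s .$$
The radial and spherical sectional curvatures are $\kappa/W$ and $(1-q^2)/W$. We have
$$|q|\le1,\qquad0\le\kappa\le C_n.$$
The first bound says that the radial superharmonic conformal factor is nonincreasing in both stereographic charts. The bound $\kappa\ge0$ is (5). The upper bound on $\kappa$ follows from Proposition 2.4 applied to translated and rescaled flows, since a symmetric limit can have poles only at the ends.

The flow equation and its second derivative are
$$w_\tau=e^w\big(\tfrac2k\kappa+1-q^2\big)-1,\tag9$$
$$\kappa_\tau=\tfrac1k(e^w\kappa)_{ss}-(qe^w\kappa)_s+(1-3q^2)e^w\kappa+2e^wq^2(1-q^2).\tag{10}$$
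So for every $C^{1,1}$ function $\psi\ge0$ with compact support in $s$,
$$\frac d{d\tau}\int\kappa\psi\ge\int\kappa\Big[\psi_\tau+e^w\big(\tfrac1k\psi_{ss}+q\psi_s+(1-3q^2)\psi\big)\Big].\tag{11}$$

**Lemma 4.1.** *Let $I=[-2\pi,2\pi]$. If $\|w\|_{C^2(I)}<\varepsilon_n$ at one time, then $\|w\|_{C^1(I)}\le Ce^{-T/4}$ at all earlier times.*

*Proof.* Let $\chi=\cos^2(s/4)$ on $I$, extended by zero. On $I$ we have $\frac1k\chi''+\chi\ge\frac34\chi+\frac1{8k}$. Put $K=\int\kappa\chi$ and $X=(\int w\chi,\int q\chi)$. While $w$ and $q$ are small on $I$, (9) and (11) give
$$K'\ge\tfrac34K+\tfrac1{16k}\int_I\kappa,\qquad X'=X+O\Big(|X|^2+\int_I\kappa\Big).\tag{12}$$
Here we used $\|w\|_{C^1(I)}\le C(|X|+\int_I\kappa)$.

For a small fixed $\delta$, the function $N=K+\delta|X|$ then satisfies $N'\ge\frac34N$. Since $\kappa\le C$, we have $\int_I\kappa\le CK^{1/3}$. So smallness of $N$ implies smallness of $w$ and $q$. A backward continuity argument gives $N\le Ce^{-3T/4}$. ∎

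**Proof of Theorem A.** By Section 3, it remains to treat $g=Wg_c$ with $W(\cdot,t_j)/W(0,t_j)\to1$ smoothly on compact sets. Fix a large $j$ and choose the time origin so that $t_j=-W(0,t_j)$. Lemma 4.1 gives $W/|t|\to1$ on $I$. This conclusion does not depend on the time origin, and the argument applies to every translate of $I$. So $g$ is a neck flow. ∎

From now on $g$ is a neck flow, so $w\to0$ in $C^\infty_{\rm loc}$ as $\tau\to-\infty$. Estimates are for large $T$, and constants may depend on the flow. Set
$$\mu=\frac{ks}{2T},\qquad J=T\Big(1-\frac{\mu^2}k\Big).$$

**Lemma 4.2.** *Where $J\ge18\log T$, we have $|w|+|q|\le CT^7e^{-J}$.*

*Proof.* Let $f=J-17\log T$ and $\psi=T^{-5}e^Jf_+^2$. We have $J_\tau=-1-\mu^2/k$, $J_s=-\mu$ and $J_{ss}=-k/(2T)$. Hence, on $\{f>0\}$,
$$T^5e^{-J}\big(\psi_\tau+\tfrac1k\psi_{ss}+\psi\big)=\frac{9f^2}{2T}+\frac{f(33-2J)}T+\frac{2\mu^2}k\ge\frac{2f^2}T+\frac{2\mu^2}k-\frac{C\log^2T}T .$$
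Either $\mu^2\ge k/2$ or $f\ge T/3$, so the right side is at least $(1+f^2)/T$ for large $T$.

Also $\psi+|\psi_s|+|\psi_{ss}|\le CT^{-5}e^J(1+f^2)$. So there is $T_0=T_0(n)$ such that, by (11), $\int\kappa\psi$ is nondecreasing in $\tau$ whenever $T\ge T_0$ and
$$|w(0,\tau)|+|q(0,\tau)|\le T^{-3},\qquad\int_{f>0}\kappa\le T^{-3}.\tag{13}$$
Indeed, (13) gives $|w|+|q|\le CT^{-2}$ on $\{f>0\}$.

Translate $w$ in $\tau$. By Lemma 4.1 we may assume that the first inequality in (13) holds for all $T\ge T_0$. We may also assume that, at $T_0$, the second is strict and $\int\kappa\psi\le1$.

As $T$ increases, $\int\kappa\psi\le1$ for as long as (13) holds. The set $\{0<f<T^{-4}\}$ has length $O(T^{-4})$, so during this time
$$\int_{f>0}\kappa\le CT^{-4}+T^{5+8-17}<T^{-3}.$$
Hence (13) holds for all $T\ge T_0$, and $\int_{f\ge1}\kappa e^J\le T^5$.

Now (12) gives $X'=X+O(T^5e^{-T})$, so $|X|\le CT^6e^{-T}$. Integrating $\kappa$ twice from $s=0$ proves the estimate on $\{f\ge1\}$. Undoing the translation changes $J$ by $O(1)$. ∎

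Since $w$ is convex, it lies above its tangent line at $s=0$. Therefore
$$w\ge-CT^7e^{-T}(1+|s|)\qquad\text{for all }s.\tag{14}$$

## 5. The potential and the linear problem

### 5.1 The equation for the potential

Put
$$F(w)=\frac{1-e^{-\beta w}}\beta,\quad G(w)=\frac{1-e^{-\gamma w}}\gamma,\quad\mathcal A=1-\frac4{k^2}\partial_s^2,\quad\mathcal L=\partial_\tau-\frac1k\partial_s^2-1 .$$
Then $\mathcal L=\partial_\tau-\beta+\gamma\mathcal A$ and $\mathcal LE_\xi=0$. Also $z=\mathcal A^{-1}F(w)$, where $\mathcal A^{-1}$ is convolution with $\frac k4e^{-k|s|/2}$. The integral converges by (14).

Equation (9) says that $\partial_\tau F(w)=\beta F(w)-\gamma\mathcal AG(w)$. Therefore
$$z_\tau=\beta z-\gamma\,(G\circ F^{-1})(\mathcal Az),\qquad\text{equivalently}\qquad\mathcal Lz=-Q(\mathcal Az),\tag{15}$$
where $Q(x)=1-(1-\beta x)^{1/p}-\gamma x$. We have $0\le Q(x)\le Cx^2$ for $x<1/\beta$. Since $G\circ F^{-1}$ is increasing, (15) obeys the comparison principle on bounded domains. We abbreviate $Q(\mathcal Az)$ to $Q$.

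By convexity, $w$ is nondecreasing in at least one direction from each point. So $F(w)_+\le2\mathcal A^{-1}F(w)_+$. Together with (14), this gives, on any fixed region $|s|\le C'T$,
$$-CT^8e^{-T}\le z<\frac1\beta,\qquad F(w)\le2z+CT^8e^{-T},\qquad Q\le C\min(1,z^2)+Ce^{-3T/2}.\tag{16}$$
For all $s$, (14) gives $z\ge-C\exp(e^{-T/2}|s|)$.

### 5.2 The cone

Let $\mathcal C_r=\{|s|\le cT+r\}$ and $\mathcal C=\mathcal C_0=\{|\mu|\le M\}$. Put
$$y_\pm=\pm s-cT,\qquad E_\pm=E_{\pm m}=e^{my_\pm},\qquad S=E_0+E_++E_-,\qquad E^*=\max_{|\xi|\le m}E_\xi .$$
Note that $2M-m=k/m$. We use the identities
$$E_\xi=e^{-J-T(\xi-\mu)^2/k}=e^{\xi y_+-T(m-\xi)(k/m-\xi)/k},\qquad\mathcal Le^{\alpha y_\pm}=\tfrac1k(\alpha-m)\big(\tfrac km-\alpha\big)e^{\alpha y_\pm}.\tag{17}$$
Define
$$\Phi=E_0^{5/4}+\sum_\pm E_\pm^{5/4}\quad(n\le5),\qquad\Phi=E_0^{5/4}+\sum_\pm\big(2E_\pm-E_\pm^{5/4}\big)\quad(n\ge6).$$
Then (3) reads $z=h_{a,b,\nu}+O(\Phi)$ in $\mathcal C$. By (17), in $\mathcal C$,
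$$\mathcal L\Phi\ge C^{-1}S^{5/4},\qquad C^{-1}S^{5/4}\le\Phi\le CS^\theta,\qquad|\Phi_{ss}|\le C\Phi,\tag{18}$$
and $\Phi\ge1$ on the lateral boundary. The first identity in (17) also gives, in $\mathcal C$,
$$E_\eta\le C\Phi\,e^{-T(|\eta|-k/m)^2/k}\qquad\text{for }|\eta|\ge k/m.\tag{19}$$

**Lemma 5.1.** *In $\mathcal C$ we have $E^*\le S^{3/4}$. The function $h=h_{a,b,\nu}$ satisfies $|h|+|h_{ss}|\le CS^{2/3}$ there, with $C$ depending only on $n$ and a bound for $|a|+|b|+\|\nu\|$.*

*Proof.* If $|\mu|\ge m$, then $E^*=E_\pm\le1$. If $|\mu|\le m$, then $E^*=e^{-J}$, and the nearest $\xi\in\{0,\pm m\}$ satisfies $(\xi-\mu)^2\le(k-\mu^2)/3$. So $S\ge e^{-4J/3}$.

By (17), $T^2E_\xi\le CE_\xi^{8/9}$ for $|\xi|\le m/2$, and $(1+|y_+|)E_\xi\le CE_\xi^{8/9}$ for $m/2\le\xi\le m$. Moreover $E_\xi^{8/9}\le S^{2/3}$.

Estimate the first quotient in (2) by Taylor's theorem when $|\xi|\le m/2$, and termwise otherwise. The second quotient equals $E_\xi(1-e^{2(M-\xi)y_+})/(M-\xi)$. It lies between $0$ and $E_\xi\min\{2|y_+|,(M-\xi)^{-1}\}$. The third is symmetric. This bounds $h$.

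Applying $\partial_s^2$ turns the first quotient into $E_\xi$. It multiplies each of the others by $\xi^2$ and adds $-4ME_{\pm2M-\xi}=O(\Phi)$. This bounds $h_{ss}$. ∎

### 5.3 Traces

We use the Appell transform. Put $\vartheta=k/(4T)$ and $\hat f(\mu,\vartheta)=\sqrt{T/(\pi k)}\,e^Jf$. Then
$$(\partial_\vartheta-\partial_\mu^2)\hat f=\tfrac4kT^2\,\widehat{\mathcal Lf},\qquad\widehat{f_s}=(\mu+2\vartheta\partial_\mu)\hat f,\tag{20}$$
and $\hat E_\xi$ is the heat kernel centered at $\xi$. The cone becomes the strip $|\mu|\le M$, and $\tau=-\infty$ becomes $\vartheta=0$. The Dirichlet heat kernel of the strip is $\hat D_\xi$, where
$$D_\xi=\sum_{j\in\mathbb Z}\big(E_{\xi+4jM}-E_{2M-\xi+4jM}\big).$$

Let $\mathcal T$ be the space of smooth functions on $\mathbb R$ that are odd about both $M$ and $-M$. The *trace* of $f$ is the functional $\varphi\mapsto\lim_{\vartheta\to0}\int_{-M}^M\hat f\varphi\,d\mu$ on $\mathcal T$, when the limit exists.

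For $n\le5$, $\hat\Phi$ is exponentially small in $T$. For $n\ge6$, it is bounded by an exponentially small term plus two multiples of heat kernels centered at $\pm M$, where $\varphi$ vanishes. So every function that is $O(\Phi)$ has zero trace. For $n\le5$ the same is true of functions that are $O(T^B\Phi)$.

Define
$$\Lambda_{a,b,\nu}(\varphi)=a\varphi(0)+b\varphi'(0)+\int\Big[\frac{\varphi(\xi)-\varphi(0)-\xi\varphi'(0)}{\xi^2}+\frac{\varphi(\xi)}{M-\xi}+\frac{\varphi(\xi)}{M+\xi}\Big]d\nu .$$

**Lemma 5.2.** *(a) A continuous functional $\Lambda$ on $\mathcal T$ equals $\Lambda_{a,b,\nu}$, for a unique triple with $\nu\ge0$ on $[-M,M]$, if and only if $\Lambda(\varphi)\ge0$ whenever $\varphi\ge0$ on $[-M,M]$ and $\varphi(0)=0$.*

*(b) If $\nu$ is supported in $[-m,m]$, then $\Lambda_{a,b,\nu}(\xi\mapsto D_\xi)=h_{a,b,\nu}+O(\Phi)$ in $\mathcal C$. In particular, $h_{a,b,\nu}$ has trace $\Lambda_{a,b,\nu}$.*

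*Proof.* (a) Let $\varphi_0=\sin^2\frac{\pi\xi}{2M}\cos\frac{\pi\xi}{2M}$. The elements of $\mathcal T$ with $\varphi(0)=\varphi'(0)=0$ are the products $\varphi_0\chi$, with $\chi$ smooth and even about $\pm M$. The hypothesis says that $\chi\mapsto\Lambda(\varphi_0\chi)$ is a positive measure on $[-M,M]$.

The function $\varphi_0\cdot\big(\xi^{-2}+\frac{2M}{M^2-\xi^2}\big)$ is positive and continuous on $[-M,M]$. Dividing the measure by it gives $\nu$. Then $\Lambda-\Lambda_{0,0,\nu}$ depends only on $\varphi(0)$ and $\varphi'(0)$, which determines $a$ and $b$. The converse is clear.

(b) The difference consists of terms $E_\eta$ with $|\eta|\ge k/m$, which are summably $O(\Phi)$ by (19). Small denominators occur only near $\xi=0$ and $\xi=\pm M$. There the relevant terms combine into difference quotients, of order at most two, of $E_\eta$ with $|\eta|\ge k/m+m/2$. Each derivative in $\eta$ costs a factor $CT|\eta|$, which (19) absorbs. ∎

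It follows that the triple in (3) is unique.

## 6. Every neck flow satisfies (3)

**Step 1: $|z|\le CT^{19}E^*$ in $\mathcal C$.** The lower bound is in (16). For the upper bound, note that $e^{-k|s-s'|/2}E^*(s')\le E^*(s)$, since $m\le k/2$.

Let $n\ge6$. Lemma 4.2 and $F<1$ give $F(w)\le CT^{18}E^*$ in $\mathcal C$. So the cone contributes at most $CT^{19}E^*$ to $z$. Its complement contributes at most $C(E_++E_-)$.

Let $n\le5$. On $|s|\le T$ we have $|\mu|\le m$, and Lemma 4.2 applies. This region contributes at most $CT^8E^*$. For the region $s\ge T$, let
$$Y=e^{\beta T}\int_T^\infty e^{-ks/2}F(w)\,ds .$$
We have $\partial_\tau F=\beta F-\gamma\mathcal AG$ and $\mathcal Ae^{-ks/2}=0$. So $Y'$ consists only of boundary terms at $s=T$; by (14) there are none at infinity.

At $s=T$ we have $J=(\beta-k/2)T$, so Lemma 4.2 gives $|Y'|\le CT^7$. Hence $|Y|\le CT^8$. By (14), the same bound holds with $F_+$ in place of $F$. The region $s\ge T$ therefore contributes at most $CT^8e^{ks/2-\beta T}=CT^8E_+$. The region $s\le-T$ is symmetric.

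**Step 2: if $n\ge6$, then $|z|\le CS^{2/3}$ in $\mathcal C$.** Suppose that, for some $B>0$,
$$|z|\le CT^B(1+J)e^{-J}\qquad\text{for }m/2\le\mu\le m.\tag{21}$$
We show that (21) holds with $B'=(B-\frac14)_+$ in place of $B$.

Let $\rho=m-\mu$, so that $J\asymp T\rho$ for $\mu\ge0$. Let $\chi=\sin\frac{4\pi\rho}{3m}$ and $\mathcal M=\int_{m/4}^m\hat z\chi\,d\mu$. By (16), $\hat z\ge-C$ on $[m/4,m]$. The boundary terms in $\int\hat z_{\mu\mu}\chi$ are positive multiples of values of $\hat z$. So, with $\lambda=(4\pi/3m)^2$,
$$\frac d{d\vartheta}\big(e^{\lambda\vartheta}\mathcal M\big)\ge-C-CT^2\int_{m/4}^m\hat Q\chi\,d\mu .$$

On $[m/4,m/2]$, Step 1 and (16) give $T^2\hat Q\le C$. On $[m/2,m]$, use (16) and $\min(1,z^2)\le|z|^{1+\varepsilon}$, where $0<\varepsilon<1$ and $\varepsilon B<\frac14$. Then
$$T^2\int\hat Q\chi\le C+CT^{\frac52+(1+\varepsilon)B}\int\rho(1+J)^2e^{-\varepsilon J}d\mu\le CT^{\frac12+(1+\varepsilon)B}.$$
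Since $|d\vartheta|=\frac k4T^{-2}dT$, integrating toward $\vartheta=0$ gives $\mathcal M\le CT^{B'}$.

The function $f=(\hat z-\hat E_+)_+$ is a subsolution of the heat equation that vanishes near $\rho=0$. So $f/\rho$ is a radial subsolution in $\mathbb R^3$, with radial variable $\rho$. The parabolic mean value inequality at scale $\sqrt{\vartheta/2}$ gives $f/\rho\le C\vartheta^{-3/2}T^{B'}$ for $\rho\le m/2$. Together with the lower bound in (16), this is (21) with $B'$.

Starting from Step 1, finitely many repetitions give $B=0$. The same holds for $\mu\le-m/2$. For $|\mu|\le m/2$ we have $J\ge3T/4$, and Step 1 suffices. Thus $|z|\le Ce^{-8J/9}\le CS^{2/3}$ in $\mathcal C$.

**Step 3: a linear solution close to $z$.** By Steps 1 and 2 and (16), $Q\le CT^BS^{5/4}$ in $\mathcal C$ for some $B\ge0$, and $B=0$ if $n\ge6$. In either case (18) gives $\mathcal L(T^B\Phi)\ge C^{-1}T^BS^{5/4}$ for large $T$.

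Let $h_i$ solve $\mathcal Lh_i=0$ in $\mathcal C\cap\{\tau>-i\}$, with initial value $z$ and zero lateral values. The maximum principle gives $-C\Phi\le h_i-z\le CT^B\Phi$, uniformly in $i$. A subsequence converges to an ancient solution $h^\circ$ with zero lateral values and
$$-C\Phi\le h^\circ-z\le CT^B\Phi.\tag{22}$$

The function $\hat h^\circ$ is a Dirichlet solution of the heat equation in the strip, bounded by a power of $\vartheta^{-1}$. Hence the coefficients of its expansion in Dirichlet eigenmodes grow at most polynomially. So it has a trace $\Lambda$, which is continuous on $\mathcal T$, and $h^\circ=\Lambda(\xi\mapsto D_\xi)$. By (22), $\Lambda$ is also the trace of $z$.

**Step 4: the form of $\Lambda$.** By Step 1, $\Lambda$ is supported in $[-m,m]$. By (16), $\hat z\ge-CT^8\hat E_0$. So $\Lambda(\varphi)\ge0$ if $\varphi\ge0$ on $[-M,M]$ and $\varphi$ vanishes near $0$.

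On $|\mu|<m/2$, Lemma 4.2 gives $\hat w-\widehat{\mathcal Az}=O(\widehat{w^2})\to0$ uniformly. By (20), $\widehat{w_{ss}}\to\mu^2(1-4\mu^2/k^2)\Lambda$ in distributions there. Since $w_{ss}\ge0$, we get $\mu^2\Lambda\ge0$ near $0$.

By a partition of unity and Lemma 5.2, $\Lambda=\Lambda_{a,b,\nu}$ with $\nu\ge0$ on $[-m,m]$, and $h^\circ=h_{a,b,\nu}+O(\Phi)$.

Finally, the first inequality in (22) and Lemma 5.1 give $z\le CS^{2/3}$ in all dimensions. So we may repeat Steps 3 and 4 with $B=0$. This proves (3). ∎

## 7. Uniqueness

**Lemma 7.1.** *Suppose that, on $\mathbb R$ and for $\tau\ll0$,*
$$d_\tau\le\beta d-\gamma\sigma\mathcal Ad,\qquad\sigma>0,\qquad\sigma\ge1-e^{-T/2}(1+|s|),\qquad d\le C\exp(e^{-T/2}|s|),$$
*with $\sigma$ continuous. If $d\le C\Phi$ in $\mathcal C$, then $d\le0$ on $\mathbb R$ for $\tau\ll0$.*

*Proof.* Suppose $Y\ge0$ satisfies $\mathcal LY\ge0$ and $0\le\mathcal AY\le C_nY$ on a subset of $\mathcal C_r$, where $r\ge0$. Then
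$$Y_\tau-\beta Y+\gamma\sigma\mathcal AY=\mathcal LY+\gamma(\sigma-1)\mathcal AY\ge-Ce^{-T/2}(1+cT+r)Y .$$
So $\Omega_rY$ is a supersolution of the equation for $d$, where
$$\Omega_r(\tau)=\exp\Big(C\int_T^\infty e^{-T'/2}(1+cT'+r)\,dT'\Big).$$

We have $\mathcal A(E_\pm\zeta(y_\pm))=E_\pm\big[(1-\frac{4m^2}{k^2})\zeta-\frac4{k^2}(2m\zeta'+\zeta'')\big]$. By this and (17), the following choices of $Y$ are allowed:

- $E_0$ and $E_\pm$;
- $(1+r-y_\pm)E_\pm$, if $n\ge6$;
- $e^{-\delta\tau}(2-e^{2(y_\pm-r)})E_\pm$ on the strip $-N\le y_\pm\le r$, for small $\delta=\delta(N,r)>0$.

*Step 1: $d_+\to0$ as $\tau\to-\infty$, uniformly where $y_+$ or $y_-$ is bounded.* Consider the strip $-N\le y_+\le r$ at sufficiently negative times. Put $\zeta_N=e^{-mN/4}$ if $n\le5$, and $\zeta_N=(1+r-y_+)/N$ if $n\ge6$. On both sides of the strip, the hypotheses give
$$d\le C(e^{-mr}+\zeta_N)E_+,$$
with $C$ independent of $N$ and $r$.

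Add $C_{N,r}\,e^{-\delta(\tau-\tau')}(2-e^{2(y_+-r)})E_+$ to the right side, so that it also dominates $d$ at time $\tau'$. Apply the maximum principle and let $\tau'\to-\infty$. This gives $d\le C\Omega_r(e^{-mr}+\zeta_N)E_+$ in the strip. Now let $\tau\to-\infty$, then $N\to\infty$, then $r\to\infty$.

*Step 2.* Fix $\tau_0\ll0$ independently of $r$. For $\tau\le\tau_0$ we then have $\Omega_r\le Ce^{mr/4}$, and $d\le Ce^{mr/4}$ on the lateral boundary of $\mathcal C_r$.

Let $Y_0=S$ if $n\le5$, and $Y_0=E_0+\sum_\pm(1+r-y_\pm)E_\pm$ if $n\ge6$. The ratio $\Phi/Y_0$ is small when $T$ is large and both $y_\pm$ are very negative. Together with Step 1, this shows that $d_+/Y_0\to0$ uniformly in $\mathcal C_r$ as $\tau\to-\infty$.

The maximum principle in $\mathcal C_r$ therefore gives, for every $\varepsilon>0$,
$$d\le\Omega_r\big(\varepsilon Y_0+Ce^{-3mr/4}(E_++E_-)\big).$$
Let $\varepsilon\to0$ and then $r\to\infty$. ∎

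Let $d=z_1-z_2$ for two neck flows. By (15), $d_\tau=\beta d-\gamma\sigma\mathcal Ad$, where
$$\sigma=\frac{G(w_1)-G(w_2)}{F(w_1)-F(w_2)}\ge e^{\min(w_1,w_2)}.$$
By (14), the conditions on $\sigma$ and on the growth of $d$ hold. If the triples agree, Lemma 7.1 applies to $\pm d$. So $z_1=z_2$, and hence $w_1=w_2$, for $\tau\ll0$. ∎

## 8. Existence

Fix $(a,b,\nu)$. Choose measures $\nu_j\rightharpoonup\nu$, each consisting of finitely many atoms in $(-m,m)\setminus\{0\}$, with atoms on both sides of $0$. Let $h_j=h_{a,b,\nu_j}$.

**Step 1: initial data.** In this step $j$ is fixed. By (19), $h_j=h^0+o(S)$ in $\mathcal C$ as $\tau\to-\infty$, where
$$h^0=e^\tau(a'+b's)+\sum_ic_iE_{\xi_i},\qquad c_i>0 .$$
Since $|\xi_i|<k/2$, the function $f=\mathcal Ah^0$ has the same form. It is strictly convex and tends to $+\infty$ at both ends.

On the interval $\{f\le1/m\}$ we have $|s|\le CT$, so $f\ge-o(1)$ and $|f_s|\le1+o(1)$ there. Extend $f$ from this interval to a smooth function $w^0$ with $w^0_{ss}>0$ and $w^0_s=2\tanh(s-s_\pm)$ near $\pm\infty$. Then $|t|e^{-w^0}g_c$ is a smooth positively curved metric on $\mathbb S^n$, with round caps.

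In $\mathcal C$ we have $|f|\le C\min(S^{2/3},e^{-\varepsilon T})$ for some $\varepsilon>0$. Outside $\mathcal C$ we have $|f|\le Ce^{-\varepsilon|s|}S$. After decreasing $\varepsilon$, it follows that
$$|F(w^0)-f|\le C\min(f^2,|f|)\le Ce^{-\varepsilon(T+|s|)}S\qquad\text{on }\mathbb R .$$
Since $S(s')\le e^{k|s-s'|/2}S(s)$, this gives $\mathcal A^{-1}F(w^0)=h^0+o(S)$.

Choose $\tau_j\le-j$ so negative that $|\mathcal A^{-1}F(w^0)-h_j|\le S/j$ in $\mathcal C$ at time $\tau_j$. Let $w_j$ be the Yamabe flow on $\mathbb S^n$ starting from $w^0$ at that time, and let $z_j$ be its potential. By (Q4), $w_j$ remains convex, and $|\partial_sw_j|\le2$.

**Step 2: barriers.** All constants are now independent of $j$. Since $\mathcal Lz_j\le0$ and $z_j<1$, the maximum principle, (18) and Lemma 5.1 give
$$z_j\le h_j+S/j+C\Phi\qquad\text{in }\mathcal C.\tag{23}$$

For the lower bound, take $r$ large and put $\varrho=e^{-mr}$. Work in $\mathcal C_{-r}$ for $\tau\le\tau_0(r)$, where $S\le3\varrho$. Define
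$$\underline z=h_j-S/j-K\Phi,\qquad K=C_1\varrho^{2/3-\theta}.$$
On the lateral boundary $\Phi\ge\varrho^\theta$. So $\underline z\le-\varrho^{2/3}$ there, if $C_1$ is large independently of $r$.

By (18), $K\Phi\le CS^{2/3}$, and hence $|\mathcal A\underline z|\le CS^{2/3}$, with $C$ independent of $r$. For $r$ large this is less than $1/\beta$, and
$$\mathcal L\underline z\le-C^{-1}KS^{5/4}\le-Q(\mathcal A\underline z).$$
Fix such an $r$. Then $\underline z$ is a subsolution of (15), and $\underline z\le z_j$ at time $\tau_j$.

Suppose $z_j\ge\underline z$ in $\mathcal C_{-r}$ up to some time. At that time $|z_j|\le Ce^{-2T/3}$ on $[-5,5]$. For a bump function $\chi$ we have $\int F(w_j)\chi=\int z_j\,\mathcal A\chi$. So each of the intervals $[-5,-3]$, $[-1,1]$, $[3,5]$ contains a point where $|w_j|\le Ce^{-2T/3}$. By convexity,
$$|w_j|\le Ce^{-2T/3}\ \text{ on }[-3,3],\qquad w_j\ge-Ce^{-2T/3}(1+|s|)\ \text{ on }\mathbb R.\tag{24}$$

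Hence $z_j\ge-CTe^{-2T/3}>-\varrho^{2/3}$ on the lateral boundary, provided $\tau_0$ is sufficiently negative. This strict inequality persists for a short time. By comparison, so does $z_j\ge\underline z$.

Moreover, (24) and Lemma 2.1 bound $\ell$ from below, while $u_t\le0$. So the flow cannot become singular. It follows that $w_j$ exists on $[\tau_j,\tau_0]$ and satisfies (23), (24) and $z_j\ge\underline z$ there.

**Step 3: the limit.** By (24) and $|\partial_sw_j|\le2$, the $w_j$ are locally uniformly bounded. A subsequence converges smoothly on compact sets to a convex ancient solution $w$ of (9) with $|w_s|\le2$. The corresponding metrics have $\mathrm{Ric}\ge0$.

By (24) and dominated convergence, $z_j\to z$. Also $h_j\to h_{a,b,\nu}$, since the integrand in (2) is continuous in $\xi$. The barriers give (3) in $\mathcal C_{-r}$. In the rest of $\mathcal C$, both $z$ and $h_{a,b,\nu}$ are bounded and $\Phi\ge\varrho^\theta$, so (3) holds there too.

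The argument for (24) applies on every bounded interval. So $w\to0$ locally uniformly, and the limit is a neck flow. This completes the proof of Theorem B. ∎

## 9. Proof of Theorem C

**(1)** The potential of $W(s,t+t_0)$ is $z(s,\tau')+t_0e^\tau+O(e^\tau S^{2/3})$, where $\tau'=\tau+O(e^\tau)$. By Lemma 5.1, $h_\tau=h+h_{ss}/k=O(S^{2/3})$. Since $e^\tau S^{2/3}\le C\Phi$, only $a$ changes, and it changes by $t_0$.

Translating $(s,\tau)$ multiplies the integrand in (2) by $E_\xi(s_0,\tau_0)$, up to bounded multiples of $e^\tau$, $se^\tau$ and $E_{\pm2M-\xi}=O(\Phi)$.

**(2)** The cylinders $W=-t-a$ have the triples $(a,0,0)$. Suppose $\kappa$ vanishes at some point. The strong maximum principle applied to (10) gives $\kappa\equiv0$ and $q^2(1-q^2)\equiv0$ at earlier times. So $q\equiv0$ and the flow is a cylinder.

Otherwise $\kappa>0$, and hence $|q|<1$. At a closed end the curvature is isotropic, and $R>0$ there by the strong maximum principle.

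**(3)** By convexity, the end is complete if and only if $w_s\le0$. Suppose this holds for $\tau\ll0$. Then $z_s\le0$. So $|z|\le CT^{19}E_0$ in $\mathcal C\cap\{s\ge0\}$, and taking traces gives $\nu((0,m])=0$. By (20), we also have $\xi\Lambda\le0$ near $0$.

Test this with $\chi(\xi/\varepsilon)$, where $\chi\ge0$ has compact support, $\chi(0)=\chi'(0)=1$, and $\chi\le1$ on $(-\infty,0]$. We obtain
$$b+\frac{\nu(\{0\})}\varepsilon+\int_{\xi<0}\frac{1-\chi(\xi/\varepsilon)}{|\xi|}\,d\nu\le C\varepsilon .$$
Letting $\varepsilon\to0$ gives the stated conditions.

Conversely, assume these conditions. Differentiating (2) gives $h_s\le C\Phi$ in $\mathcal C$. Lemma 7.1, applied to $z(s+1,\tau)-z(s,\tau)$, shows that $z(s+1,\tau)\le z(s,\tau)$ for $\tau\ll0$. If the end closed up, then $z\to1/\beta>z(0,\tau)$ as $s\to+\infty$. This is a contradiction.

**(4)** By (3), the flow is compact. Here $h=h^0+O(\Phi)$ with $h^0=e^\tau(s^2/2+\tau/k+2/M)$. Since $\mathcal L(z-h^0)\le0$, Lemma 7.1 with $\sigma=1$ gives $z\le h^0$ on $\mathbb R$. By (16), $\limsup_{\tau\to-\infty}w(AT,\tau)\le0$ for every $A>0$.

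Suppose $|t|R$ were bounded. Then $w_\tau\le C_1$. Since $w\ge2s-C$ at a fixed time, we would have $w(AT,\tau)\ge(2A-C_1)T-C$. For $A>C_1/2$ this is a contradiction.

**(5)** By (3), the flow lives on $\mathbb R^n$, with its complete end at $s=+\infty$. Here $h=h^0+O(\Phi)$ with $h^0=e^\tau(a'+b's)+\int E_\xi\,d\nu'$, where $b'=b+\int|\xi|^{-1}d\nu<0$ and $\nu'\ge0$ is supported in $(-m,0)$. Lemma 7.1 gives $z\le h^0$. So $W(s,t_0)\to\infty$ as $s\to+\infty$, for any fixed $t_0\ll0$.

Cap off $g(t_0)$ beyond $s=i$ as in Section 8, and let $W_i$ be the resulting compact flows. By (Q4), (8) and $|q|\le1$,
$$C^{-1}W(s,t_0)-C(t-t_0)\le W_i(s,t)\le W(s,t_0)\qquad\text{for }s\le i-1.$$
With Lemma 2.1, this shows that the lifespans tend to infinity. A subsequence converges to a flow on $\mathbb R^n\times[t_0,\infty)$ with $\mathrm{Ric}\ge0$. It is complete, since $W\to\infty$ at the end. By (Q5) it continues $g$, so $g$ is eternal.

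An eternal soliton must be steady. Each of its time translates would then be a translate in $s$ by some $s_0$. By (1), $\nu=e^{\xi s_0}\nu$, which forces $s_0=0$. But a nonzero time translation changes $a$. So the flow is not a soliton. ∎

## References

- [CDK] B. Choi, P. Daskalopoulos, J. King, *Type II singularities on complete non-compact Yamabe flow*, arXiv:1809.05281.
- [CGS] L. Caffarelli, B. Gidas, J. Spruck, *Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth*, Comm. Pure Appl. Math. 42 (1989).
- [CH] G. Carron, M. Herzlich, *Conformally flat manifolds with nonnegative Ricci curvature*, Compos. Math. 142 (2006).
- [Ch] B. Chow, *The Yamabe flow on locally conformally flat manifolds with positive Ricci curvature*, Comm. Pure Appl. Math. 45 (1992).
- [CKM] H. Chen, S. Kim, M. Musso, *Symmetry breaking and moduli for ancient Yamabe flows on the sphere*, arXiv:2606.22355.
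- [CMM] G. Catino, C. Mantegazza, L. Mazzieri, *On the global structure of conformal gradient solitons with nonnegative Ricci tensor*, Commun. Contemp. Math. 14 (2012).
- [CSZ] H.-D. Cao, X. Sun, Y. Zhang, *On the structure of gradient Yamabe solitons*, Math. Res. Lett. 19 (2012).
- [DHS] P. Daskalopoulos, R. Hamilton, N. Sesum, *Classification of ancient compact solutions to the Ricci flow on surfaces*, J. Differential Geom. 91 (2012).
- [DKS] P. Daskalopoulos, J. King, N. Sesum, *Extinction profile of complete non-compact solutions to the Yamabe flow*, Comm. Anal. Geom. 27 (2019).
- [DPKS] P. Daskalopoulos, M. del Pino, J. King, N. Sesum, *Type I ancient compact solutions of the Yamabe flow*, Nonlinear Anal. 137 (2016); *New type I ancient compact solutions of the Yamabe flow*, arXiv:1601.05349.
- [DPS] P. Daskalopoulos, M. del Pino, N. Sesum, *Type II ancient compact solutions to the Yamabe flow*, arXiv:1209.5479.
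- [DS] P. Daskalopoulos, N. Sesum, *The classification of locally conformally flat Yamabe solitons*, Adv. Math. 240 (2013).
- [GS] Th. Gallay, S. Slijepčević, *Energy flow in formally gradient partial differential equations on unbounded domains*, J. Dynam. Differential Equations 13 (2001).
- [GWZ] H. Guo, K. Wang, M. Zhou, *The Hamel–Nadirashvili conjecture for the Fisher–KPP equation*, arXiv:2610.27896.
- [He] L. I. Hedberg, *On certain convolution inequalities*, Proc. Amer. Math. Soc. 36 (1972).
- [HN] F. Hamel, N. Nadirashvili, *Travelling fronts and entire solutions of the Fisher–KPP equation in $\mathbb R^N$*, Arch. Ration. Mech. Anal. 157 (2001).
- [HP] M. A. Herrero, M. Pierre, *The Cauchy problem for $u_t=\Delta u^m$ when $0<m<1$*, Trans. Amer. Math. Soc. 291 (1985).
- [K] J. R. King, *Exact polynomial solutions to some nonlinear diffusion equations*, Physica D 64 (1993).
- [Ma] S. Maeta, *Complete gradient Yamabe solitons*, arXiv:2610.21078.
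- [Y] R. Ye, *Global existence and convergence of Yamabe flow*, J. Differential Geom. 39 (1994).
- [Z] S. Zhu, *The classification of complete locally conformally flat manifolds of nonnegative Ricci curvature*, Pacific J. Math. 163 (1994).
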